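\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\sR}{\mathsf R}
\newcommand{\sP}{\mathsf P}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\title{Quantum Loewner evolution in two clocks:\\ parameter range, phases and continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

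\begin{abstract}
Ang and Mithal constructed quantum Loewner evolution (QLE) in quantum natural time, and found its phases, for the parameters corresponding to SLE$_\kappa$ with $\kappa\in(4-2\sqrt3,4)\cup(4,4+2\sqrt3)\cup(9,\infty)$. We construct it, with the same phases and Markov properties, for every $\kappa>3-2\sqrt2$. Below this threshold we show that the tip of the SLE curve cannot be resampled.

For $\kappa>1$ our process is driven by the boundary chaos measure that appears in the QLE dynamics of Miller and Sheffield. We prove that their capacity time QLE also has three phases, in the sense of quantum area, for all $\kappa>1$. Finally, we show that quantum natural time QLE grows continuously in capacity when $\kappa\ne4$. The main tool is an exact description of the radial quantum zipper at a capacity-typical time.
\end{abstract}

\tableofcontents

\section{Introduction}

The dielectric breakdown model \cite{NPW} grows a cluster in a graph one site at a time, favoring each boundary site in proportion to the $\eta$th power of its harmonic measure. It interpolates between the Eden model ($\eta=0$) and diffusion-limited aggregation ($\eta=1$). As a candidate for its scaling limit on random planar maps, Miller and Sheffield \cite{MS} introduced QLE$(\gamma^2,\eta)$, a growth process on a $\gamma$-Liouville quantum gravity (LQG) surface. They run a radial SLE$_\kappa$, move its tip to a random boundary point every $\delta$ units of capacity, and let $\delta\to0$ along a subsequence. The parameters are tied by
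\[
\gamma=\min(\sqrt\kappa,4/\sqrt\kappa),\qquad \eta=\tfrac3\kappa-\tfrac12 .
\]
This process, \emph{capacity time QLE}, is nontrivial for $\kappa>1$.

Ang and Mithal \cite{AM}, extending the case $\kappa=6$ of \cite{MS2}, move the tip every $\delta$ units of quantum natural time instead. They establish three phases and several Markov properties of the limit for
\begin{equation}\label{eq-old}
\kappa\in(4-2\sqrt3,\,4)\cup(4,\,4+2\sqrt3)\cup(9,\infty).
\end{equation}
Their input is unavailable at $\kappa=4$. At the other missing values, the measure from which they draw the new tip vanishes. They leave open the phases of capacity time QLE, and the continuity of their process in capacity.

Our starting point is that the clock which triggers the moves need not be the clock in which the process is observed. Each clock has its own rule for resampling the tip, and any such matched pair preserves the Markov properties in quantum natural time.

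\subsection{Construction of quantum natural time QLE}

Put $Q=\frac\gamma2+\frac2\gamma$ and
\begin{equation}\label{eq-const}
\sigma=\frac2{\sqrt\kappa},\qquad \alpha=Q-\frac\sigma2,\qquad
a=\begin{cases}\sqrt\kappa/2&\kappa\le8\\ \gamma&\kappa\ge8\end{cases},\qquad \beta=2a-\sigma .
\end{equation}
These are the $\alpha,\beta$ of \cite{AM}. Let $\Lambda$ be the law of the Liouville field on $\D$ with insertions $(\alpha,0)$ and $(\beta,1)$, conditioned to have boundary length $1$ (see Sections~\ref{sec-prelim} and~\ref{sec-crit}). Let $\wt\Lambda$ be its uniformly rotated version. In the range \eqref{eq-old}, $\wt\Lambda$ is the law $P_{\alpha,\beta,1}$ of \cite{AM}. For $\kappa>1$ we define $\delta$-QLE as follows.
\begin{itemize}
\item Sample $\phi\sim\wt\Lambda$ and start an independent radial SLE$_\kappa$ at the boundary insertion.
\item Let $U$ be uniform on $[0,1]$. At each capacity time $\delta(U+n)$, $n\geq0$, uniformize the unexplored domain and restart the SLE at a point drawn from the boundary chaos $e^{-\phi/\sqrt\kappa}$ of the new field.
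\item Parametrize the hulls by the accumulated quantum natural time.
\end{itemize}
For $3-2\sqrt2<\kappa\le1$ we use a different clock and chaos, built in Section~\ref{sec-thick}.

\begin{theorem}\label{thm-exist}
For every $\kappa>3-2\sqrt2$, $\delta$-QLE is well defined and has subsequential limits as $\delta\to0$.
\end{theorem}

We call any such limit $(\phi,(K_s)_{[0,\cS]})$ a QLE$(\gamma^2,\eta)$. The theorem covers the entire curve $\eta=\frac{3\gamma^2}{16}-\frac12$, $\gamma\in(0,2]$. On the curve $\eta=\frac3{\gamma^2}-\frac12$ it covers $\gamma\in(\sqrt2-1,2]$. Up to the endpoint, no resampling of the tip can do better. Thickness and clocks are defined in Section~\ref{sec-delta}.

\begin{theorem}\label{thm-sharp}
Let $\kappa<3-2\sqrt2$, and cut a field with law $\Lambda$ along an independent radial SLE$_\kappa$. Almost surely, at every positive time the tip is the only boundary point of thickness less than $-2$. Consequently, a rule for moving the tip which preserves the occupation measure of some clock must leave the tip in place.
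\end{theorem}

\subsection{Phases and Markov properties}

Let $\cA_\phi$ be the quantum area measure. Let $T(s)$ be the capacity of $K_s$, $\phi_{T(s)}$ the uniformized field outside $K_s$, and $L_s$ its boundary length. The next two theorems extend \cite[Theorems 1.3--1.6]{AM} from \eqref{eq-old} to all $\kappa>3-2\sqrt2$.

\begin{theorem}\label{thm-phase}
The following hold almost surely.
\begin{itemize}
\item (Dilute phase) If $\kappa\le4$, then $\cA_\phi(K_\cS)=0$.
\item (Swallowing phase) If $4<\kappa<8$, then $s\mapsto\cA_\phi(K_s)$ is strictly increasing, equals the sum of its jumps, and is continuous at $\cS$. Also $K_\cS=\ol\D$.
\item (Space-filling phase) If $\kappa\ge8$, then $\cA_\phi(K_s)=s$ for all $s\le\cS$, and $K_\cS=\ol\D$.
\end{itemize}
\end{theorem}

A component of the interior of $K_s\setminus\bigcup_{u<s}K_u$ is said to be \emph{swallowed} at time $s$. Write $\QD(\ell)^\#$ for the law of the quantum disk with boundary length $\ell$.

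\begin{theorem}\label{thm-markov}
The process $L$ has the same law as for radial SLE$_\kappa$. Moreover:
\begin{enumerate}
\item Given $\{s<\cS\}$, $L|_{[0,s]}$ and the surfaces swallowed by time $s$, the field $\phi_{T(s)}-\frac2\gamma\log L_s$ has law $\wt\Lambda$.
\item If $\kappa\le4$, then $\cS$ and the surface $(\D\setminus K_\cS,\phi)$ have the same joint law as for SLE$_\kappa$. For $\kappa<4$, the law of this surface given $L$ is $\QD(L_\cS)^\#$.
\item If $4<\kappa<8$, one surface is swallowed at each jump of $L$, and none at other times. Given $L$ these surfaces are independent, and a jump of size $\ell$ carries the law $\QD(\ell)^\#$.
\end{enumerate}
\end{theorem}

\subsection{Comparison with capacity time QLE}

The next result answers \cite[Question 7.7]{AM}, previously known only for $\kappa=6$.

\begin{theorem}\label{thm-cont}
If $\kappa\ne4$, then $T$ is a.s.\ an increasing homeomorphism from $[0,\cS)$ onto $[0,\infty)$. This also holds for the process of \cite{AM}.
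\end{theorem}

The proof also shows that, for $\kappa<4$, the boundary length at capacity $t$ is $1+2T^{-1}(t)$ for a.e.\ $t$. So the time parametrization can be recovered from the field and the hulls, which settles the remaining case of \cite[Question 7.5]{AM}.

Write $\cL^b_\phi$ for the boundary chaos $e^{b\phi/2}$, and $\mu^\#$ for the normalization of a finite measure $\mu$.

\begin{theorem}\label{thm-drive}
Let $\kappa>1$. In capacity time, QLE$(\gamma^2,\eta)$ is the Loewner chain with driving measure $\nu_t=(\cL^{-\sigma}_{\phi_t})^\#$ for a.e.\ $t$.
\end{theorem}

This is the driving measure prescribed by the QLE dynamics of \cite{MS}. It has no atoms and has full support, so the process is not a curve.

\begin{theorem}\label{thm-MS}
Let $\kappa>1$, and let $(h',(K^{\rm cap}_t)_{t\geq0})$ be any capacity time QLE of \cite{MS}. Almost surely, the function $t\mapsto\cA_{h'}(K_t^{\rm cap})$ is
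\begin{itemize}
\item identically zero if $\kappa\le4$;
\item strictly increasing and equal to the sum of its jumps if $4<\kappa<8$;
\item strictly increasing and continuous if $\kappa\ge8$.
\end{itemize}
\end{theorem}

This answers the question of \cite[Section 8.2]{MS} for quantum area. We do not treat its Lebesgue measure version. For $\kappa\le1$ we do not identify the driving measure, and we do not prove that the limit differs from SLE. We also do not show that our limits coincide with those of \cite{AM}.

\subsection{Quantum zippers}

The natural time zippers of \cite{AM}, which rest on \cite{She,DMS,AY1,AY2}, say that at a fixed natural time the tip carries a $\beta$-insertion. We show that at a capacity-typical time it carries a $(-\sigma)$-insertion, \emph{even given the past of the boundary length process} (Proposition~\ref{prop-cap}). The tip can therefore be resampled at such times without disturbing that process.

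The reshuffling idea and the capacity rule are due to \cite{MS}. Passing between clocks is the classical Palm--Revuz calculus \cite{Rev}. Identifying a measure through its behavior under Cameron--Martin shifts is in the spirit of \cite{Sha}. The limiting arguments for the phases adapt those of \cite{AM}.

\medskip\noindent\textbf{Outline.} Section~\ref{sec-prelim} collects preliminaries. Section~\ref{sec-zip} proves the zipper results, including $\kappa=4,8$. Section~\ref{sec-delta} studies $\delta$-QLE and proves Theorem~\ref{thm-sharp}. Section~\ref{sec-limit} takes limits and proves Theorems~\ref{thm-exist}, \ref{thm-cont} and~\ref{thm-drive}. Section~\ref{sec-phases} treats the phases, and Section~\ref{sec-open} lists open problems.

\section{Preliminaries}\label{sec-prelim}

\subsection{Fields and measures}

Let $h$ be the free boundary Gaussian free field (GFF) on $\D$ with covariance $G(z,w)=-\log|z-w|-\log|1-z\bar w|$. Put
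\[
h_b=h-\alpha\log|z|-b\log|z-1|,\qquad h'=h_{-\sigma}-\sigma\log|z| .
\]
Let $\cL_\phi=\cL^\gamma_\phi$ be the quantum length measure, $L(\phi)$ its total mass, and $\bar\phi=\phi-\frac2\gamma\log L(\phi)$. At $\gamma=2$ we use the critical measures. We use standard facts about chaos \cite{BP,HRV,Pow}. In particular, $L(h_b)$ has all negative moments. For $\gamma<2$ it has the positive moments of order below $\min(\frac4{\gamma^2},\frac2\gamma(Q-b))$.

For $b<Q$, let $M_b$ be the law of $\bar h_b$ weighted by $L(h_b)^{(\sigma-b)/\gamma}$. The Liouville field $\LF_b$ is the law of $h_b+c$, where $c$ has the infinite law $e^{(b-\sigma)c/2}dc$. Equivalently, it is the law of $\psi+c$ under $M_b(d\psi)\,e^{(b-\sigma)c/2}dc$. For $\kappa\ne8$ we set $\Lambda=M_\beta^\#$.

For univalent $f:\D\to\D$ write $f^*\phi=\phi\circ f+Q\log|f'|$. A \emph{field} is an element of $H^{-1}_{\rm loc}(\D)$ together with its area measure, which is given the vague topology. We define $\cA_{f^*\phi}$ as the pullback of $\cA_\phi$, so that $(f,\phi)\mapsto f^*\phi$ is continuous. For $\gamma<2$, this pullback is the chaos of $f^*\phi$ for all $f$ at once \cite{SW}. For $\gamma=2$ we use that fact only for $f$ independent of $\phi$, and conditional laws at a fixed natural time refer to the distribution alone.

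\begin{proposition}[{\cite[Theorem 5.1]{MS}}]\label{prop-MS}
Let $f_t$ map $(\D,0,1)$ to the unexplored domain, the origin and the tip of a radial SLE$_\kappa$ at capacity time $t$, the curve being independent of $h$. Then $f_t^*h'$ has the law of $h'$ modulo additive constants.
\end{proposition}

For $|b|<2$, let $\sR_b$ be the kernel which samples $u$ from $(\cL_\phi^b)^\#$ and rotates the field so that $u$ goes to $1$. By Girsanov's theorem \cite[Lemma 2.7]{AM}, the insertion of a uniformly rotated $h_b$ has conditional law $(\cL^b)^\#$ given the field. Hence
\begin{equation}\label{eq-resample}
M_b\sR_b=M_b .
\end{equation}
This remains true if a radial function is added to $h_b$ and any rotation invariant weight is used.

\subsection{Two estimates}

Fix a smooth, radial, nonincreasing probability density $\varrho$ supported in $B_{1/20}(0)$, and put $Y(\phi)=(\phi,\varrho)$. Let $f:\D\to\D$ be univalent, with $f(0)=0$ and $|f'(0)|=e^{-t}$. The mean value property gives:
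\begin{equation}\label{eq-Y}
\begin{gathered}
Y(f^*h_b)\text{ is Gaussian with mean }-\tfrac\sigma2t+\text{const and variance }t+\text{const};\\
G(f_*\varrho)(z)=-\log|z|\quad\text{for }z\notin f(\ol{B_{1/20}(0)}).
\end{gathered}
\end{equation}

We will use the following \emph{oscillation bound}. Take a family of test functions of integral zero, supported in a ball of radius $r$ at distance at least $cr$ from $\partial\D$, and bounded in $C^1$ after rescaling to the unit ball. Then the supremum of $|(h,\rho)|$ over the family has Gaussian tails, uniformly in the ball.

Define a rotation invariant functional
\[
\tau_N(\phi)=\sup\big(\{0\}\cup\{-\log|f'(0)| : f:\D\to\D\text{ univalent},\ f(0)=0,\ Y(f^*\phi)>-N\}\big).
\]
Composing maps shows that $\tau_N(f^*\phi)\le(\tau_N(\phi)-t)^+$.

\begin{lemma}\label{lem-tau}
There is a variable $Z$, depending only on $h|_{B_{1/2}(0)}$ and having all moments, such that $Y(f^*h_b)\le Z-\sigma t/4$ for all $f$ as above. Hence $\tau_N(h_b+c)\le\frac4\sigma(Z+N+c)^+$, and $\Lambda[\tau_N]<\infty$ for $\kappa\neq 8$.
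\end{lemma}
\begin{proof}
For $t\in[n,n+1]$, Koebe's theorem shows that the oscillation bound applies to the functions $f_*\varrho-e^{2n}\varrho(e^n\cdot)$. The pairing of $h$ with $e^{2n}\varrho(e^n\cdot)$ has variance $n+O(1)$. Now use the mean in \eqref{eq-Y} and a union bound over $n$. The last claim follows from H\"older's inequality, since the weight defining $\Lambda$ has a moment of order greater than one.
\end{proof}

We also use a standard consequence of Lusin's theorem.

\begin{lemma}\label{lem-lusin}
If random variables $X_k$ in a Polish space have a common law and converge a.s.\ to $X$, then $g(X_k)\to g(X)$ in probability for every Borel map $g$ to a Polish space.
\end{lemma}

\section{The radial quantum zipper at a capacity-typical time}\label{sec-zip}

Let $\phi_0\sim\Lambda$, and let $\xi$ be an independent radial SLE$_\kappa$ from $1$ to $0$, parametrized by capacity. In this section and the next, $f_t$ is the centered map of Proposition~\ref{prop-MS} and $\phi_t=f_t^*\phi_0$. Let $S(t)$ be the quantum natural time of $\xi[0,t]$, which is continuous and strictly increasing. Let $\cS=S(\infty)$, let $T=S^{-1}$ with $T=\infty$ on $[\cS,\infty)$, and let $L_s=L(\phi_{T(s)})$. Adding a continuous function $v$ to the field multiplies $dS(t)$ by $e^{av(\xi(t))}$.

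The \emph{record} $\cR_s$ consists of $s$, the path $L|_{[0,s]}$, and the surfaces swallowed by natural time $s$. The \emph{state} $X_t=(\cR_{S(t)},\phi_t)$ is a strong Markov process, since the only new randomness is the driving Brownian motion.

\begin{proposition}[{\cite[Section 3]{AM}}]\label{prop-AM}
Let $\kappa\notin\{4,8\}$.
\begin{enumerate}
\item[(a)] We have $\cS<\infty$. If $\kappa<4$, then $L_s=1+2s$ and $\P[\cS>s]=(1+2s)^{-4/\kappa}$. If $4<\kappa<8$, then $L$ is c\`adl\`ag with dense jumps, and tends to $0$ at $\cS$. If $\kappa>8$, then $L$ is a Brownian motion with variance $4\tan(2\pi/\kappa)s$, stopped on hitting $0$.
\item[(b)] Given $\{s<\cS\}$ and $\cR_s$, the field $\bar\phi_{T(s)}$ has law $\Lambda$.
\item[(c)] The surfaces cut out by $\xi$ are quantum disks, as described in Theorem~\ref{thm-markov}(2) and (3).
\end{enumerate}
\end{proposition}

The formula for $\P[\cS>s]$ follows from \cite[Proposition 3.8]{AM}. Indeed, that result says that $\cS$ has density proportional to $\ell|\QD(\ell)|\propto\ell^{-1-4/\kappa}$ at $\ell=1+2s$.

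\begin{proposition}\label{prop-cap}
For every $\kappa>0$ there is a $\sigma$-finite measure $\pi$ on records such that, for $H,\Phi\ge0$,
\begin{equation}\label{eq-cap}
\E\int_0^\infty H(\cR_{S(t)})\,\Phi(\bar\phi_t)\,dt=\pi(H)\,M_{-\sigma}(\Phi).
\end{equation}
For $\kappa\notin\{4,8\}$, $\pi(H)$ is a constant multiple of $\E\int_0^\cS H(\cR_s)L_s^{-2a/\gamma}ds$.
\end{proposition}

Note that $M_{-\sigma}(Y>-N)<\infty$, because on this event $L(h_{-\sigma})^{2\sigma/\gamma}\le e^{\sigma(Y(h_{-\sigma})+N)}$.

\subsection{The case $\kappa\notin\{4,8\}$}

\begin{proof}[Proof of Proposition~\ref{prop-cap} for $\kappa\notin\{4,8\}$]
It suffices to treat bounded $H$ which vanish unless $s\le K$ and $L_s\in[1/K,K]$, and for which $s\mapsto H(\cR_s)$ has countably many discontinuities. Such $H$ determine measures on records. Put
\[
\Pi_H(F)=\int e^{-\sigma c}\,\E\int_0^\infty H(\cR_{S(t)})F(\phi_t+c)\,dt\,dc,\qquad
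C_H=\E\int_0^\cS H(\cR_s)L_s^{2(\sigma-a)/\gamma}ds .
\]
We will show that $\Pi_H$ is a multiple of $\LF_{-\sigma}$.

\medskip\noindent\textbf{Step 1: A limit formula.}
Fix $r<1/2$, and let $\vartheta\le\log2$ be the time at which the curve leaves $B_r(1)$. For a field $\phi$ let $g_\eps(\phi)=\eps^{-1}\E[T^\phi(\eps)\wedge\vartheta]$, where the expectation is over the curve only. Let $\mathbf m=\LF_\beta/|M_\beta|$. This is the law of $\psi+c$ under $\Lambda(d\psi)e^{(a-\sigma)c}dc$.

Let $F(\phi)=F_0(\phi)\chi(L(\phi))$. Here $\chi\in C_c(0,\infty)$, and $F_0$ is a compactly supported continuous function of $Y(\phi)$ and one other pairing $(\phi,\rho)$. We claim that
\begin{equation}\label{eq-palm}
\Pi_H(F)=C_H\lim_{\eps\to0}\mathbf m[Fg_\eps].
\end{equation}
By Proposition~\ref{prop-AM}(b) and a shift of $c$,
\[
C_H\,\mathbf m[Fg_\eps]=\int e^{(a-\sigma)c}\,\E\int_0^\cS H(\cR_s)\,(Fg_\eps)(\phi_{T(s)}+c)\,ds\,dc .
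\]
Put $\eps'=\eps e^{-ac}$, and let $\vartheta_s$ be $\vartheta$ for the curve mapped out at time $T(s)$. By the strong Markov property, we may replace $g_\eps(\phi_{T(s)}+c)$ by $\eps^{-1}[(T(s+\eps')-T(s))\wedge\vartheta_s]$. Fubini's theorem turns the right side into
\[
\int e^{-\sigma c}\,\E\int_0^\infty\frac1{\eps'}\int_{(S(t)-\eps')^+}^{S(t)}H(\cR_s)F(\phi_{T(s)}+c)\,1_{t<T(s)+\vartheta_s}\,ds\,dt\,dc .
\]
For small $\eps$ the indicator equals $1$, by continuity of the driving function. So the inner average converges to $H(\cR_{S(t)})F(\phi_t+c)$ for all but countably many $t$. The integrand is bounded. It vanishes unless $c$ lies in a fixed compact set and $t\le\tau_N(\phi_0)+\log2$ for a fixed $N$. Lemma~\ref{lem-tau} and dominated convergence give \eqref{eq-palm}.

\medskip\noindent\textbf{Step 2: $\Pi_H(|Y|\le1)<\infty$.}
Write $Y_t$ and $\ell_t$ for $Y$ and $L$ evaluated at $f_t^*h_\beta$. Integrating out $c$ and using the definition of $\Lambda$, we get, for $0<p<2a/\gamma$,
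\[
\Pi_H(|Y|\le1)\le C\int_0^\infty\E\big[e^{\sigma Y_t}\ell_0^{-2a/\gamma}1_{\ell_t\le K\ell_0}\big]dt
\le C\int_0^\infty\E\big[e^{\sigma Y_t}\ell_0^{\,p-2a/\gamma}\ell_t^{-p}\big]dt .
\]
Condition on the curve. By \eqref{eq-Y}, the weight $e^{\sigma Y_t}$ has constant mean. Outside a compact subset of $f_t(\D)$, it turns $h_\beta$ into $h'-2a\log|z-1|\ge h'-2a\log2$. So the last expectation is at most
\[
C\,\E\Big[L(h')^{p-2a/\gamma}\cdot\big(Le^{-\gamma Y/2}\big)^{-p}(f_t^*h')\cdot e^{-p\gamma Y(f_t^*h')/2}\Big].
\]
The first two factors have all moments. Their laws do not depend on $t$, by Proposition~\ref{prop-MS}. The variable $Y(f_t^*h')$ is Gaussian with mean $\sigma t/2+O(1)$ and variance $t+O(1)$. Hence, for small $p$, the $L^3$ norm of the third factor decays exponentially in $t$. H\"older's inequality completes the step.

\medskip\noindent\textbf{Step 3: Cameron--Martin shifts.}
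Let $\rho\in C_c^\infty(\D)$ have integral zero, and let $v=G\rho$. Girsanov's theorem gives
\begin{equation}\label{eq-girs}
\LF_b[F(\phi)e^{(\phi,\rho)}]=Z_b\,\LF_b[F(\phi+v)],\qquad Z_b=\exp\big(\tfrac12(v,\rho)+\alpha v(0)+\tfrac b2v(1)\big).
\end{equation}
Let $\omega$ be the oscillation of $v$ on $B_r(1)$, and put $\lambda=e^{-av(1)+a\omega}$. The scaling of natural time gives $g_\eps(\phi+v)\le\lambda g_{\lambda\eps}(\phi)$.

Take $F_0\ge0$ and $0\le\chi\le1$. Since $L(\phi+v)/L(\phi)$ is bounded above and below, $\chi(L(\phi+v))\le\chi_+(L(\phi))$ for some cutoff $\chi_+\le1$. Applying \eqref{eq-palm}, then \eqref{eq-girs} with $b=\beta$, and then \eqref{eq-palm} again, we find
\[
\Pi_H[F_0\,e^{(\phi,\rho)}\chi(L)]\le\lambda Z_\beta\,\Pi_H[F_0(\phi+v)].
\]
Let $\chi\uparrow1$ and $r\to0$. Then $\lambda Z_\beta\to Z_{-\sigma}$, because $\beta-2a=-\sigma$. The reverse inequality is proved in the same way. So $\Pi_H$ satisfies \eqref{eq-girs} with $b=-\sigma$ for every $F_0$.

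By its definition and Step 2, $\Pi_H$ gives $Y$ a law of the form $Ce^{-\sigma y}dy$ with $C<\infty$. Letting $F_0$ increase to a function $g(Y)$, we see that \eqref{eq-girs} determines $\Pi_H[g(Y)e^{(\phi,\rho)}]$ for all $g$ and $\rho$. Therefore $\Pi_H=c_HC_H\LF_{-\sigma}$, and by \eqref{eq-palm} the constant $c_H$ does not depend on $H$. Testing this against $\Phi(\bar\phi)\chi(L(\phi))$ gives \eqref{eq-cap} with $HL_s^{2\sigma/\gamma}$ in place of $H$.
\end{proof}

\subsection{The cases $\kappa=4$ and $\kappa=8$}\label{sec-crit}

We take limits, as \cite{HP} did for the chordal zipper at $\kappa=4$. At $\kappa=8$ we have $\beta=Q$, and a Bessel process appears as in \cite{DKRV}. As $\kappa\uparrow4$ we normalize length as $\cL^\gamma/(2-\gamma)$. This only shifts all fields by a constant.

\begin{lemma}\label{lem-crit}
As $\kappa\uparrow4$, the law $\Lambda$ converges weakly, as a law on distributions, to its value at $\kappa=4$. As $\kappa\downarrow8$, it converges jointly with the total area to a law on fields of boundary length $1$, which we take as the definition of $\Lambda$ at $\kappa=8$. In both cases $\Lambda[\tau_N^2]$ stays bounded, and $M_{-\sigma}$ converges on bounded continuous functions supported in $\{Y>-N\}$.
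\end{lemma}
\begin{proof}
Let $\kappa\uparrow4$. The normalized length measure of $h$ converges in probability to the critical one \cite[Section 4]{APS}. By \cite{Rem}, its total mass is a constant, bounded above and below, times $\mathbf e^{-\gamma^2/4}$, where $\mathbf e$ is a standard exponential variable. So its negative moments and its moment of order $1/2$ stay bounded. By scaling, the dyadic arc at distance $r$ from $1$ contributes $O(r^{1/4+o(1)})$ to $\E[L(h_\beta)^{1/2}]$, where $o(1)\to0$ as $\kappa\uparrow4$. Thus $L(h_\beta)$ converges in probability, and the weight $L(h_\beta)^{4/\gamma^2-1}$ tends to $1$ in $L^2$. Lemma~\ref{lem-tau} then bounds $\Lambda[\tau_N^2]$.

Let $\kappa\downarrow8$, so that the weight is $L^{-1}$. By Girsanov's theorem we may replace $h_\beta$ by $h_\beta-Y(h)-\frac\gamma2G\varrho$ in the definition of $\Lambda$. Pass to the strip coordinate $w=\log\frac{1+z}{1-z}$. On $\{\operatorname{Re}w=1+u\}$, $u\geq0$, the field is
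\[
V_u=\sqrt2B_u-(Q-\beta)u
\]
plus a stationary lateral field, a Gaussian constant and a bounded function. The Brownian motion $B$ is independent of these terms and of the field on $\{\operatorname{Re}w\le1\}$.

The maximum $y$ of $V$ is exponential with rate $Q-\beta\to0$. Given $y$, Williams' decomposition \cite{Wil} shows that $V$ converges to the following process: $\sqrt2B$ run until it hits $y$, followed by $y-\sqrt2R$, where $R$ is a three-dimensional Bessel process. We may couple so that, after its maximum, $V$ lies below $y-\sqrt2R$ throughout the limit.

Given $V$, the length and the square root of the area of the $n$th unit box have mean at most $C\exp(\frac\gamma2\max_{[n,n+1]}V)$. These bounds have uniformly small tails when summed over $n$. Subcritical chaos is continuous in $\gamma$, so given $y$ the field, its length and its area converge jointly. The unit box following the maximum shows that $\E[L^{-p}\mid y]\le C_pe^{-p\gamma y/2}$ for every $p>0$. After dividing by $Q-\beta$, we may therefore integrate over $y$ by dominated convergence. The same bound, Cauchy--Schwarz and Lemma~\ref{lem-tau} control $\Lambda[\tau_N^2]$.

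In both cases, the claim for $M_{-\sigma}$ follows by dominated convergence from the bound noted after Proposition~\ref{prop-cap}.
\end{proof}

\begin{proposition}\label{prop-crit}
Propositions~\ref{prop-AM}(a), (b) and~\ref{prop-cap} hold for $\kappa=4$ and $\kappa=8$. For $\kappa=4$, natural time is half the total quantum length of the two sides of the curve. For $\kappa=8$ it is quantum area.
\end{proposition}
\begin{proof}
Take $\kappa_k\uparrow4$ or $\kappa_k\downarrow8$. Along a subsequence, couple so that the initial fields, the driving functions and the pairs $(\cS^k,L^k)$ converge, and so that $T^k$ converges to a nondecreasing $T'$ at its continuity points. The limiting field and curve are independent, and $(\cS,L)$ is as in (a). Let $S'$ be the generalized inverse of $T'$.

Let $q$ be a time at which $T'$ is a.s.\ continuous. On $\{q<\cS\}$ the variables $Y(\phi^k_{T^k(q)})$ are tight, and so are the $\tau_N(\phi_0^k)$. Hence $T'(q)<\infty$ and $\phi^k_{T^k(q)}\to\phi_{T'(q)}$. Thus (b) holds at time $T'(q)$.

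Next take bounded continuous $H$ and $\Phi$, supported where $L_s\in[1/K,K]$ and $Y>-N$ respectively. The integral in \eqref{eq-cap} converges a.s. It is bounded by a multiple of $\tau_{N'}(\phi^k_0)$ for some $N'$, and so is uniformly integrable. Therefore \eqref{eq-cap} holds in the limit, with $S'$ in place of $S$ and $\phi_t-\frac2\gamma\log L_{S'(t)}$ in place of $\bar\phi_t$. In particular, $L(\phi_t)=L_{S'(t)}$ for a.e.\ $t$ with $L_{S'(t)}>0$.

For $\kappa=4$ this says $L(\phi_t)=1+2S'(t)$, so $S'$ is natural time. It is continuous and strictly increasing because, for a.e.\ $t$, $\cL_{\phi_t}$ has no atoms and has full support. For $\kappa=8$ the total areas converge, so the hull at time $T'(q)$ has area $q$ and the disk has area $\cS$. As SLE$_8$ is a space-filling curve \cite{LSW}, $S'$ is again natural time. Finally, (b) extends to all times by right-continuity.
\end{proof}

\section{The $\delta$-QLE process}\label{sec-delta}

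A \emph{clock} is a continuous additive functional $A$ of the process $X$. Its \emph{occupation measure} is
\[
\Gamma^A=\E\int_0^\infty\delta_{X_t}\,dA_t .
\]
We write $\Gamma$ for the occupation measure of capacity, $A_t=t$. The kernel $\sR_b$ acts on states by leaving the record fixed. We call $(A,b)$ \emph{admissible} if $|b|<2$, $\Gamma^A\sR_b=\Gamma^A$, and either $A_t=t$ or $0<|\Gamma^A|<\infty$.

By \eqref{eq-resample} and Proposition~\ref{prop-cap}, capacity is admissible with $b=-\sigma$ when $\kappa>1$. For $3-2\sqrt2<\kappa\le1$ we use the pair given by Proposition~\ref{prop-thick} below.

\begin{definition}\label{def-delta}
Let $(A,b)$ be admissible, and let $U$ be uniform on $[0,1]$. Run $X$, and apply $\sR_b$ each time the accumulated clock passes a value $\delta(U+n)$, $n\ge0$. The resulting SLE segments generate a Loewner chain. Rotate the chain and the initial field by one independent uniform angle, and parametrize the hulls by accumulated natural time. The result is $\delta$-QLE.
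\end{definition}

\subsection{Properties of $\delta$-QLE}

A \emph{step} is the path of the state between consecutive restarts, or before the first one. We cut SLE into steps at the same clock values, without moving the tip.

\begin{proposition}\label{prop-steps}
The process $\delta$-QLE is well defined. Its states just before the restarts have intensity $\delta^{-1}\Gamma^A$, and its steps have the same intensity measure as those of SLE.
\end{proposition}
\begin{proof}
Let $\mu$ be the sub-probability law of $X$ at clock value $\delta U$. Let $\sP$ be the sub-Markov kernel which runs $X$ for $\delta$ units of the clock. Since $U$ is uniform, $\Gamma_\delta:=\delta^{-1}\Gamma^A=\sum_{n\geq0}\mu\sP^n$. Hence
\[
\Gamma_\delta=\mu+\Gamma_\delta\sP=\mu+\Gamma_\delta\sR_b\sP .
\]
Iterating gives $\Gamma':=\sum_n\mu(\sR_b\sP)^n\le\Gamma_\delta$. In particular, every restart and every step of $\delta$-QLE is a.s.\ defined, and $\Gamma'$ is the intensity of the states before restarts. The restarts do not accumulate, since they are either equally spaced or finite in number.

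We have $\Gamma^A(\tau_N>0)<\infty$. For capacity, this is because $\Gamma(\tau_N>0)\le\Lambda[\tau_N]$. The remainder $\Gamma''=\Gamma_\delta-\Gamma'$ is invariant under $\sR_b\sP$. For $x\ge0$, the set $\{\tau_N>x\}$ has finite mass and cannot be entered from outside. By invariance, no mass of $\Gamma''$ leaves it. But every step strictly decreases $\tau_N$ when it is positive. Considering all rational $x$ gives $\Gamma''(\tau_N>0)=0$. Since every field has $\tau_N>0$ for some $N$, we get $\Gamma''=0$.

The first steps of the two processes have the same law. The later steps of $\delta$-QLE start from $\Gamma'\sR_b=\Gamma_\delta$, as do those of SLE.
\end{proof}

Let $\Psi(\phi)=\int\varrho\,d\cA_\phi$. Along any Loewner chain, $\Psi(\phi_t)$ is continuous and decreases strictly to $0$, by the Schwarz lemma. Let $\zeta_\eps$ be the first time at which it is at most $\eps$. Each quantity below is a sum over steps of a functional of the step. So Proposition~\ref{prop-steps} gives the following.

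\begin{lemma}\label{lem-same}
The following are the same for $\delta$-QLE as for SLE:
\begin{enumerate}
\item[(a)] for each $s$, the law of $X_{T(s)}$ on $\{s<\cS\}$, and hence the law of the whole record;
\item[(b)] the law of $X_{\zeta_\eps}$;
\item[(c)] the capacity occupation measure $\Gamma$.
\end{enumerate}
Moreover, the area of $K_s$ is $0$ if $\kappa\le4$, the total area of the swallowed surfaces if $4<\kappa<8$, and $s$ if $\kappa\ge8$.
\end{lemma}

The $\delta$-QLE of \cite{AM} also satisfies Lemma~\ref{lem-same}. Indeed, by Proposition~\ref{prop-AM}(b) and $\Lambda\sR_\beta=\Lambda$, its $n$th step has the law of the SLE path between natural times $n\delta$ and $(n+1)\delta$.

\subsection{A clock for $\kappa\le1$}\label{sec-thick}

When $\kappa\le1$, the chaos $\cL^{-\sigma}$ vanishes. We use instead a clock carried by exceptional times, at which the field is thicker at the tip. For dyadic $r\le1$ put $\varrho_r(z)=r^{-2}\varrho((z-1+r)/r)$.

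\begin{proposition}\label{prop-thick}
If $3-2\sqrt2<\kappa\le1$, there is an admissible pair $(A,b)$.
\end{proposition}
\begin{proof}
Since $2\le\sigma<2+2\sqrt2$, we can fix $\lambda\in(0,\sqrt2)$ such that $b=2\lambda-\sigma\in(-2,2)$. Define
\[
W_r(\phi)=\frac{e^{\lambda(\phi,\varrho_r-\varrho)}}{\E[e^{\lambda(h_{-\sigma},\varrho_r-\varrho)}]},\qquad
A^r_t=\int_0^te^{-Y(\bar\phi_u)^2}W_r(\phi_u)\,du,\qquad h^r=h_{-\sigma}+\lambda G(\varrho_r-\varrho).
\]
These clocks ignore additive constants. The record is just $s$, and $\pi$ is finite by Propositions~\ref{prop-AM}(a) and~\ref{prop-cap}.

By \eqref{eq-cap} and Girsanov's theorem, the occupation measure $\Gamma^r$ of $A^r$, in the coordinates $(s,\bar\phi)$, is the product of $\pi$ and the law of $\ol{h^r}$ weighted by
\[
e^{-Y(\ol{h^r})^2}L(h^r)^{2\sigma/\gamma}\le Ce^{\sigma Y(h^r)} .
\]
This weight is bounded in $L^2$. As $r\to0$, the field $h^r$ converges to $h_b-\lambda G\varrho$, and so does its length, by dominated convergence. Thus $\Gamma^r$ converges weakly to a finite nonzero measure $\Gamma^*$. By the remark after \eqref{eq-resample}, $\Gamma^*\sR_b=\Gamma^*$. It remains to find a clock with occupation measure $\Gamma^*$.

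\medskip\noindent\textbf{Step 1: Started from $h^r$, the variables $A^r_\infty$ are tight, and $A_\theta^r\to0$ in probability as $\theta\to0$, uniformly in $r\le1/2$.}
Choose $\eps>0$ with $p:=(\frac12+\eps)(\lambda^2+\eps)<1$. Let $E_K$ be the event that
\begin{enumerate}
\item[(i)] $\operatorname{dist}(1,\xi[t,\infty))\ge K^{-1}(t\wedge1)^{1/2+\eps}$ for all $t>0$;
\item[(ii)] $W_u(h^u)\le Ku^{-\lambda^2-\eps}$ for all dyadic $u\le1$;
\item[(iii)] $\exp(-Y(\ol{f_t^*h^r})^2)\le Ke^{-t^{3/2}}$ for all $t$.
\end{enumerate}
Then $\P[E_K]\to1$ as $K\to\infty$, uniformly in $r$.

For (i), chordal SLE$_\kappa$ with $\kappa\le4$ returns from radius $R$ to radius $R'$ with probability $O((R'/R)^{8/\kappa-1})$ \cite[Theorem 1.1]{FL}. Apply Borel--Cantelli, and use that radial SLE is simple, is locally absolutely continuous with respect to chordal SLE, and leaves $B_{c\sqrt t}(1)$ by time $t\le1$. For (ii), $\log W_u(h^u)$ is Gaussian with mean $\lambda^2\log\frac1u+O(1)$ and variance $O(1+\log\frac1u)$. For (iii), use Lemma~\ref{lem-tau} and the fact that boundary length increases.

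Brownian motion started in $\operatorname{supp}\varrho_r$ hits any given curve from $1$ to $0$ before $\partial\D$ with probability at least a constant $c_0>0$. Indeed, the curve together with $[-1,0]$ separates the starting point from the upper or the lower semicircle. By conformal invariance, Brownian motion from $z\in f_t(\operatorname{supp}\varrho_r)$ hits $\xi[t,\infty)$ before $\partial\D$ with probability at least $c_0$. This forces $|z-1|\ge c\operatorname{dist}(1,\xi[t,\infty))$. Also $|z-1|\ge r/2$ by the Schwarz lemma.

Let $u\ge r$ be a dyadic number comparable to $\max(r,(t\wedge1)^{1/2+\eps})$. We have $G\varrho_r(z)=-2\log(|z-1|\vee r)+O(1)$. So on $E_K$ the function $h^r-h^u$ is bounded by $C_K$ on the images under $f_t$ of the supports of $\varrho_r$ and $\varrho$. Using (ii), and then Girsanov's theorem with the density $W_u$, we get
\begin{align*}
\E[W_r(f_t^*h^r);E_K]&\le C_K\E\big[W_r(f_t^*h^u);\,W_u(h^u)\le Ku^{-\lambda^2-\eps}\big]\\
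&\le C_Ku^{-\lambda^2-\eps}\,\E[W_r(f_t^*h_{-\sigma})].
\end{align*}
By Koebe's theorem, replacing $h_{-\sigma}$ by $h'$ costs a factor $Ce^{Ct}$. By Proposition~\ref{prop-MS}, $\E[W_r(f_t^*h')]\le C$. With (iii) we obtain, for $\theta\le\infty$,
\[
\E[A^r_\theta;E_K]\le C_K\int_0^\theta(t\wedge1)^{-p}e^{Ct-t^{3/2}}dt ,
\]
which proves the claim.

\medskip\noindent\textbf{Step 2: Passing to the limit.}
By the $L^2$ bound on the weight, Step 1 also holds for the process started from $\Gamma^r$. Write $\P_x$ for the law of the process started from the state $x$. For the process started from $\Lambda$, the Markov property gives
\begin{align*}
\E(A^r_\infty-n)^+&=\E\int1_{A^r_\infty-A^r_t>n}\,dA^r_t=\int\P_x[A^r_\infty>n]\,\Gamma^r(dx),\\
\eps\,\P\big[\sup_t(A^r_{t+\theta}-A^r_t)>2\eps\big]&\le\E\int1_{A^r_{t+\theta}-A^r_t>\eps}\,dA^r_t=\int\P_x[A^r_\theta>\eps]\,\Gamma^r(dx),\\
\E[A^r_\infty-A^r_t]&\le\Gamma^r(Y\le-N)+\E[A^r_\infty;\tau_N(\phi_0)\ge t].
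\end{align*}
So the $A^r$ are uniformly integrable, and their moduli of continuity on $[0,\infty]$ are uniformly small in $L^1$. Both properties pass to convex combinations.

By the Dunford--Pettis theorem and Mazur's lemma, there are deterministic convex combinations of $(A^r)_{r\le2^{-n}}$ which converge in $L^1$ at each rational time. They therefore converge uniformly in time, in $L^1$ and a.s.\ along a subsequence. The limit $A$ is a clock. Since $t\mapsto X_t$ is continuous, $\Gamma^A=\lim\Gamma^r=\Gamma^*$.
\end{proof}

\subsection{The threshold}

The \emph{thickness} of $\phi$ at $1$ is $\liminf_{r\to0}(\phi,\varrho_r)/\log\frac1r$, along dyadic $r$. At other boundary points it is defined by rotation. The variance of $(h,\varrho_r)$ is $2\log\frac1r+O(1)$. So a union bound over $O(1/r)$ points and the oscillation bound show that $h_{-\sigma}$ has thickness at least $-2$ at every point other than $1$. They also show that thickness at such points is preserved by all maps that extend conformally across the boundary there.

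\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
Fix $x>2\sqrt2$ with $x-\sigma<-2$, and $\eps>0$ with $x^2/4>2+\eps$. By Proposition~\ref{prop-MS}, for each $t$,
\[
\P\big[(f_t^*h',\varrho_r-\varrho)>(x-\sigma)\log\tfrac1r\big]\le r^{x^2/4+o(1)} .
\]
Take a union bound over the times $t_j=jr^{2+\eps}$ in a bounded interval. Almost surely, for small $r$, the driving function moves by $o(r)$ on each $[t_j,t_{j+1}]$. So for $t$ in this interval, $f_{t_j}^{-1}\circ f_t$ is within $o(r)$ of the identity on $B_{r/2}(1-r)$. By the oscillation bound applied to $f_{t_j}^*h'$, replacing $t_j$ by $t$ changes the pairing by $o(\log\frac1r)$.

Thus the tip of $f_t^*h'$ has thickness at most $x-\sigma$ for all $t$. The same holds for $h_\beta$ when $t>0$, because $h_\beta-h'$ is continuous at $\xi(t)$.

By Proposition~\ref{prop-cap}, for a.e.\ $t'$ all points other than $1$ have thickness at least $-2$ for $\phi_{t'}$. Given $t$ and a boundary point $u\ne1$, choose such a $t'>t$ close to $t$. Then $f_{t'}^{-1}\circ f_t$ extends conformally near $u$, and maps $u$ to a boundary point other than $1$. So $u$ has thickness at least $-2$ for $\phi_t$.

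Every $\Gamma^A$ is therefore carried by fields whose only point of thickness below $-2$ is $1$. Any nontrivial rotation leaves this set.
\end{proof}

\section{Subsequential limits of $\delta$-QLE}\label{sec-limit}

From now on $D_t$ is the unexplored domain at capacity $t$, $f_t:\D\to D_t$ satisfies $f_t(0)=0$ and $f_t'(0)>0$, and $\phi_t=f_t^*\phi$. By rotation invariance, the new $\phi_t$ is distributed as the old one rotated by an independent uniform angle. Let $\wt\Gamma$ be the field marginal of $\Gamma$, uniformly rotated.

When $4<\kappa<8$, number the swallowed regions $U_j$ by decreasing boundary length, and let $s_j$ be the natural time at which $U_j$ is swallowed. Let $F_j:\D\to U_j$ be conformal, with $F_j(0)$ drawn from quantum area and $\arg F_j'(0)$ uniform. We represent the $j$th surface in the record by $\psi_j=F_j^*\phi$.

\begin{proof}[Proof of Theorem~\ref{thm-exist}]
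The process is defined by Propositions~\ref{prop-steps} and~\ref{prop-thick}. The law of $\phi$ does not depend on $\delta$, and we include with it the measure $\cA_\phi$ on $\ol\D$. The same is true of the record, in which $L$ has the Skorokhod topology. The remaining data lie in compact spaces: the Loewner chain \cite[Section 6.1]{MS}, the maps $F_j$, and the nondecreasing function $T:[0,\infty)\to[0,\infty]$, with convergence at continuity points. So the joint laws are tight.
\end{proof}

Couple a convergent subsequence, indexed by $k$, so that it converges a.s. Take the limit $T$ to be right-continuous, and let $S$ be its generalized inverse. Put
\[
K_s=\ol\D\setminus D_{T(s)}\quad(s<\cS),\qquad K_\cS=\ol\D\setminus\operatorname{int}\bigcap_{t\ge0}D_t .
\]
Fix a countable dense set of \emph{good} times $q$, at which $T$ and $L$ are a.s.\ continuous and $q\ne\cS$ a.s.

\subsection{Stationarity and the driving measure}

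\begin{lemma}\label{lem-good}
For good $q<\cS$ we have $T(q)<\infty$, and every measurable function of $(\cR^k_q,\phi^k_{T^k(q)})$ converges in probability to the same function of $(\cR_q,\phi_{T(q)})$. For each $s$, given $\{s<\cS\}$ and $\cR_s$, the field $\phi_{T(s)}-\frac2\gamma\log L_s$ has law $\wt\Lambda$. Finally, $T$ is strictly increasing on $[0,\cS)$, and $S^k\to S$ uniformly.
\end{lemma}
\begin{proof}
On $\{q<\cS\}$, the variables $Y(\phi^k_{T^k(q)})$ and $\tau_N(\phi^k)$ are tight. So $T(q)<\infty$ and $\phi^k_{T^k(q)}\to\phi_{T(q)}$. Lemmas~\ref{lem-same}(a) and~\ref{lem-lusin} give the first claim, and the second claim at good times. Letting $q\downarrow s$ gives it at all times.

In particular $L(\phi_{T(q)})=L_q$ at good times. Since $L$ is not constant on any interval, neither is $T$. Hence $S$ is continuous, and the monotone functions $S^k$ converge uniformly.
\end{proof}

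\begin{lemma}\label{lem-occ}
We have $\E\int_0^\infty\delta_{\phi_t}dt=\wt\Gamma$. For measurable $g$ and $t_0<\infty$, $g(\phi_t^k)\to g(\phi_t)$ in $\P\otimes dt$-measure on $[0,t_0]$. If $\kappa>1$, $g$ is bounded and $t_n$ are the restart times, then $\delta_k\sum_{t_n\le t_0}g(\phi^k_{t_n})\to\int_0^{t_0}g(\phi_t)dt$ in probability.
\end{lemma}
\begin{proof}
We have $\phi_t^k\to\phi_t$ locally uniformly in $t$. If $F$ is bounded, continuous and supported in $\{Y>-N\}$, then $\int F(\phi^k_t)dt$ is bounded by a multiple of $\tau_N(\phi^k)$. This variable is integrable and its law is fixed. So the first claim follows from Lemma~\ref{lem-same}(c).

The other claims are clear for continuous $g$. The measure $\wt\Gamma$ is finite on $\{Y>-N\}$, and for large $N$ all the processes stay in this set up to time $t_0$ with high probability. Approximate $g$ there in $\wt\Gamma$-measure by a continuous function. The error is controlled uniformly in $k$, by Lemma~\ref{lem-same}(c) for the integrals and by Proposition~\ref{prop-steps} for the sums.
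\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-drive}]
Let $u_t^k$ be the driving function of the $k$th approximation. Let $\chi\in C(\partial\D)$, and put $g(\phi)=\int\chi\,d(\cL_\phi^{-\sigma})^\#$. Between restarts $u^k$ is a Brownian motion, so
\[
\int_0^{t_0}\chi(u^k_t)\,dt-\delta_k\sum_{t_n\le t_0}\chi(u^k_{t_n})\to0\quad\text{in }L^1 .
\]
The variables $\chi(u^k_{t_n})-g(\phi^k_{t_n})$ are bounded martingale differences. So $\delta_k$ times their sum tends to $0$ in $L^2$. By Lemma~\ref{lem-occ}, $\int_0^{t_0}\chi(u^k_t)dt\to\int_0^{t_0}g(\phi_t)dt$. Convergence of Loewner chains is equivalent to weak convergence of their driving measures \cite[Section 6.1]{MS}, and the result follows.
\end{proof}

\subsection{Continuity in capacity}

Here $\gamma<2$. We show that growth which removes no area must increase the boundary length. For this we need a formula for length that is monotone in the domain. Let $m_\phi(z)$ be the quantum area of $\{w:G_\D(z,w)>\log2\}$, where $G_\D$ is the Dirichlet Green's function. This is conformally invariant, and $m_{f^*\phi}\le m_\phi\circ f$ for univalent $f:\D\to\D$.

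\begin{lemma}\label{lem-mink}
There are nonincreasing functions $\varphi_n:(0,\infty)\to[0,\infty)$ with the following property. Almost surely, for every $c\in\mathbb R$, the field $\phi=h_{-\sigma}+c$ satisfies
\[
\int\chi\,\varphi_n(m_\phi)\,d\cA_\phi\to\int\chi\,d\cL_\phi
\]
for all $\chi\in C(\ol\D)$ vanishing near $1$.
\end{lemma}
\begin{proof}
We will take $\varphi_n$ to be a fixed constant times a convex combination of the functions $\theta x^{\theta-1/2}$ with $\theta\le1/n$. For such functions the conclusion is stable under adding a continuous function to the field, and compact subsets of $\D$ contribute nothing in the limit. Using finitely many M\"obius charts, it suffices to work near $[-\frac14,\frac14]$ with the GFF $\mathsf h$ on the upper half-plane whose covariance in the unit half-disk is $-\log|z-w|-\log|z-\bar w|$.

Consider the squares $B=I_B\times[r,2r]$, where $I_B$ is a dyadic interval of length $r\le r_0=\frac1{16}$. Fix one such square $B_0$ of side $r_0$. Rescaling a neighborhood of $B$ to one of $B_0$ adds to the field $Q\log(r/r_0)$ and an independent Gaussian of variance $2\log(r_0/r)$. So if $\Xi(B)$ is a local functional of the surface, homogeneous of degree $p$ in area, then
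\begin{equation}\label{eq-scale}
\E\,\Xi(B)=(r/r_0)^{\mathsf z(p)}\E\,\Xi(B_0),\qquad \mathsf z(p)=p\gamma Q-p^2\gamma^2 .
\end{equation}
Note that $\mathsf z(\frac12)=1$ and $\mathsf z'(\frac12)=2-\gamma^2/2>0$.

For a dyadic interval $I$ and $p=\frac12+\theta\le1$, put
\[
\mu_\theta(I)=\theta\sum_{I_B\subset I}\int_Bm^{p-1}d\cA .
\]
Cutting $B$ into boundedly many sets of small hyperbolic diameter gives $\int_Bm^{p-1}d\cA\le C\cA(B)^p$. Summing the geometric series from \eqref{eq-scale} gives $\E\mu_\theta(I)\to c_1|I|$ as $\theta\to0$, with $c_1\in(0,\infty)$. A shift of the field by a continuous $v$ multiplies the contribution near $x$ by $e^{\gamma v(x)/2}(1+o(1))$. So Girsanov's theorem gives
\begin{equation}\label{eq-weak}
\E[e^{(\mathsf h,\rho)}\mu_\theta(I)]\to c_1\E[e^{(\mathsf h,\rho)}\cL(I)]\quad\text{for every test function }\rho .
\end{equation}

Next we check that the $\mu_\theta(I)$ are uniformly integrable. Choose $\lambda,\eps>0$ so that $\mathsf z(p+\eps)-\lambda\eps\ge\mathsf z(p)$ for $p$ near $\frac12$. Call $B$ good if $\cA(B)\le Kr^\lambda$ and $\cA(B)^{1/2}\le K\cL(I_B)$. The good squares contribute at most
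\[
CK^2\theta\sum_{r\text{ dyadic}} r^{\lambda\theta}\cL(I)\le C_K\cL(I).
\]
By \eqref{eq-scale}, the mean contribution of the squares violating the first condition is $O(K^{-\eps})$. That of the squares violating the second is $O(\E[1+\cA(B_0);\cA(B_0)^{1/2}>K\cL(I_{B_0})])$. Both bounds are uniform in $\theta$ and vanish as $K\to\infty$. This proves uniform integrability.

Together with \eqref{eq-weak}, it shows that $\mu_\theta(I)\to c_1\cL(I)$ weakly in $L^1$. By Mazur's lemma, some sequence of convex combinations converges a.s.\ for all dyadic $I$ simultaneously.
\end{proof}

Call a field \emph{regular} if the following hold.
\begin{itemize}
\item The conclusion of Lemma~\ref{lem-mink} holds, with some boundary point $x_\phi$ in place of $1$.
\item The measure $\cL_\phi$ is finite, has no atoms and has full support.
\item For some $c,C>0$, every ball of radius $r$ in $\D$ has area at least $cr^C$, and $\cA_\phi(B_{(1-|z|)/2}(z))\le C(1-|z|)^c$ for all $z$.
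\end{itemize}
Then $\wt\Gamma$-a.e.\ field is regular. The last condition follows by Borel--Cantelli from \eqref{eq-scale}, applied with $p=-1$ and with $p$ slightly above $\frac12$.

\begin{lemma}\label{lem-strict}
Suppose that $\phi$ and $\psi=f^*\phi$ are regular and have the same total area, and that $f:\D\to\D$ is not onto. Then $L(\psi)>L(\phi)$.
\end{lemma}
\begin{proof}
By Koebe's theorem, $f(B_{(1-|z|)/2}(z))$ contains a ball of radius $|f'(z)|(1-|z|)/8$. The two area bounds then give $|f'(z)|\le C(1-|z|)^{c'-1}$ for some $c'>0$. So $f$ extends continuously to $\ol\D$; a similar argument appears in \cite[Section 8]{MS}. As $f$ is not onto, there are $\eps>0$ and an open arc $J\subset\partial\D$ on which $|f|<1-\eps$.

Let $\chi\in C(\ol\D)$ take values in $[0,1]$, and vanish on $B_{1-\eps}(0)$ and near $x_\phi$ and $f(x_\psi)$. Since $f(\D)$ has full area and $m_\psi\le m_\phi\circ f$,
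\[
\int\chi\,\varphi_n(m_\phi)\,d\cA_\phi\le\int(\chi\circ f)\,\varphi_n(m_\psi)\,d\cA_\psi .
\]
Letting $n\to\infty$ gives $\int\chi\,d\cL_\phi\le L(\psi)-\cL_\psi(J)$. Now let $\chi$ increase to $1$ on $\partial\D$ minus two points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cont}]
By Lemma~\ref{lem-good}, it suffices to show that $S$ is not constant on any interval. Let $V^k_s$ be the unexplored area at natural time $s$. By Lemmas~\ref{lem-same} and~\ref{lem-lusin}, the c\`adl\`ag processes $V^k$ converge, along a subsequence, to some $V$. For a.e.\ $t$ we have $L(\phi^k_t)=L^k_{S^k(t)}$ and $|\cA_{\phi^k_t}|=V^k_{S^k(t)}$. So Lemma~\ref{lem-occ} shows that, for a.e.\ $t$, the field $\phi_t$ is regular and
\[
L(\phi_t)\in\{L_{S(t)-},L_{S(t)}\},\qquad|\cA_{\phi_t}|\in\{V_{S(t)-},V_{S(t)}\}.
\]
If $S$ were constant on an interval, there would be two such times $t<t'$ with the same length and the same area. This contradicts Lemma~\ref{lem-strict} applied to $f_t^{-1}\circ f_{t'}$. We used only Lemma~\ref{lem-same} about the approximations, so the proof covers the process of \cite{AM}.
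\end{proof}

\section{Phases}\label{sec-phases}

We now prove Theorems~\ref{thm-phase} and~\ref{thm-markov}. The record has the same law as for SLE, and Lemma~\ref{lem-good} gives Theorem~\ref{thm-markov}(1) once the swallowed surfaces are identified. We have $\cA_\phi(K_q)=|\cA_\phi|-|\cA_{\phi_{T(q)}}|$. So Lemmas~\ref{lem-lusin}, \ref{lem-same} and~\ref{lem-good} give, for good $q<\cS$,
\begin{equation}\label{eq-area}
\cA_\phi(K_q)=\begin{cases}0&\kappa\le4\\ \sum_{s_j\le q}|\cA_{\psi_j}|&4<\kappa<8\\ q&\kappa\ge8.\end{cases}
\end{equation}
Since $D_{T(s)}=\bigcup_{q>s}D_{T(q)}$, this extends to all times $s<\cS$.

\subsection{Space-filling phase}

By \eqref{eq-area}, $\cS\le|\cA_\phi|$. The two sides have the same law, because they are equal for SLE. So they are equal a.s. The open set $\D\setminus K_\cS$ then has zero area, and is therefore empty.

\subsection{Dilute phase}

We have $\Psi(\phi_t^k)\to\Psi(\phi_t)$, and the limit is strictly decreasing in $t$. Hence $\zeta^k_\eps\to\zeta_\eps$. By Lemmas~\ref{lem-same}(b) and~\ref{lem-lusin}, the pair $(S(\zeta_\eps),\phi_{\zeta_\eps})$ has the same law as for SLE, and $D_{\zeta_\eps}$ has full area.

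Draw $z$ from $\cA_\phi^\#$ and an independent uniform angle. Let $F_\eps:\D\to D_{\zeta_\eps}$ be the conformal map with $F_\eps(0)=z$ whose derivative at $0$ has that argument. Then $(S(\zeta_\eps),F_\eps^*\phi,|\cA_\phi|)$ has the same law as for SLE. For SLE, this triple converges as $\eps\to0$ to $(\cS,\psi,|\cA_\psi|)$, where $\psi$ is an embedding of the complement of the curve.

For QLE the domains decrease. So $F_\eps$ converges either to a constant, or to a conformal map $F$ onto the component of $\D\setminus K_\cS$ containing $z$. In the first case the area measure of $F_\eps^*\phi$ tends vaguely to $0$, which the convergence in law excludes. Hence
\[
(\cS,F^*\phi,|\cA_\phi|)\overset d=(\cS,\psi,|\cA_\psi|).
\]
Thus $F(\D)$ has full area, and is the only component of $\D\setminus K_\cS$. With Proposition~\ref{prop-AM}(c), this proves the dilute phase and Theorem~\ref{thm-markov}(2).

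\subsection{Swallowing phase}

The limit $F_j$ of the maps $F_j^k$ is not constant. Otherwise, as $\cA_\phi$ has no atoms, the area measure of $\psi_j^k$ would tend vaguely to $0$. So $\psi_j=F_j^*\phi$. By Hurwitz's theorem the domains $U_j=F_j(\D)$ are disjoint, and $U_j\subset K_q$ for good $q>s_j$.

The inequality $\sum_j\cA_\phi(U_j)\le|\cA_\phi|$ has two sides with the same law, so it is an equality. With \eqref{eq-area} and the density of the jump times, this proves the swallowing phase of Theorem~\ref{thm-phase}.

For good $q<s_j$, \eqref{eq-area} shows that $U_j$ meets $D_{T(q)}$. Since $U_j^k\subset D^k_{T^k(q)}$ for large $k$, the kernel theorem gives $U_j\subset D_{T(q)}$. Hence $U_j\subset K_{s_j}\setminus\bigcup_{u<s_j}K_u$. Every swallowed domain $V$ is open, so it meets some $U_j$. It then contains $U_j$ and is swallowed at time $s_j$. To prove Theorem~\ref{thm-markov}(3), it remains to show that $V=U_j$.

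Let $\Omega_t$ be the union of $D_t$ and the $U_j$ absorbed by capacity time $t$. Let $G_{\Omega_t}$ be its Dirichlet Green's function, which vanishes between different components. Put
\[
\Theta_t=\iint\big(1-e^{-G_{\Omega_t}(z,w)}\big)\,\cA_\phi(dz)\,\cA_\phi(dw).
\]
For $\delta$-QLE and $z,w$ off the curves, $G_{\Omega_t}(z,w)$ is continuous in $t$. It obeys Hadamard's formula until $z$ or $w$ is swallowed, and is constant afterwards. So $\Theta^k_t-\Theta^k_{t'}=\int_t^{t'}J(X^k_u)\,du$, where, in terms of the field centered at the tip,
\[
J=\iint e^{-G_\D(z,w)}\operatorname{Re}\frac{1+z}{1-z}\operatorname{Re}\frac{1+w}{1-w}\,\cA(dz)\,\cA(dw).
\]
Once the unexplored area is at most $K$, $\Theta^k$ can decrease by at most $K^2$. Thus $\Gamma(J;|\cA|\le K)\le K^2$.

Let $E_n^k$ be the integral of $J(X^k_u)$ over the times at which $J>n$ and $|\cA|\le K$. By Lemma~\ref{lem-same}(c), its mean does not depend on $k$, and it tends to $0$ as $n\to\infty$. By Fatou's lemma, $\inf_n\liminf_kE^k_n=0$ a.s. By Lemma~\ref{lem-good}, after passing to a subsequence, on $\{|\cA_\phi|<K\}$ we have for all good $q<q'<\cS$ and all $n$
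\[
\Theta_{T(q)}-\Theta_{T(q')}\le n\,(T(q')-T(q))+\liminf_kE_n^k .
\]
Let $q\uparrow s_j$ and $q'\downarrow s_j$. As $T$ is continuous, the left side tends to $0$. On $U_j\times U_j$ we have $G_{\Omega_{T(q)}}\ge G_V\ge G_{U_j}=G_{\Omega_{T(q')}}$, so $G_V=G_{U_j}$ there. If $V\neq U_j$, then $V$ contains a boundary point of the simply connected domain $U_j$. At that point $G_{U_j}$ vanishes and $G_V$ does not, a contradiction. This completes the proofs of Theorems~\ref{thm-phase} and~\ref{thm-markov}.

\subsection{Capacity time QLE}

We recall the construction of \cite[Section 6]{MS}. Let $\mathsf Q^\delta(\phi,\cdot)$ be the law of the Loewner chain obtained by applying $\sR_{-\sigma}$ at the capacity times $0,\delta,2\delta,\dots$ and running SLE$_\kappa$ in between. Let $P'$ be the law of $h'$, uniformly rotated. A capacity time QLE is a weak limit $P'\otimes\mathsf Q$ of $P'\otimes\mathsf Q^{\delta_k}$ along some sequence $\delta_k\to0$.

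\begin{proof}[Proof of Theorem~\ref{thm-MS}]
Pass to a subsequence along which our $\delta_k$-QLE converges as well. Fix $t_0$, and let $\Xi$ be a bounded continuous functional of a Loewner chain up to time $t_0$.

By Koebe's theorem, $\mathsf Q^\delta(\phi,\Xi)$ depends only on the \emph{outer field}, meaning the restriction of $\phi$ to $\{|z|>e^{-t_0}/5\}$, modulo constants. Since the field marginal is fixed, $\mathsf Q^{\delta_k}(\cdot,\Xi)\to\mathsf Q(\cdot,\Xi)$ weak-$*$ in $L^\infty(P')$. So the limit also depends only on the outer field.

By Proposition~\ref{prop-cap}, $\wt\Gamma$ modulo constants has the same null sets as the law of the uniformly rotated $h_{-\sigma}$. On the outer region, $h_{-\sigma}-h'$ is a Cameron--Martin function. Hence the outer field has the same null sets under $\wt\Gamma$ as under $P'$.

Write $\theta_tf=(f_t^{-1}\circ f_{t+u})_{u\ge0}$. After each restart, our $\delta$-QLE evolves according to $\mathsf Q^\delta$. So by Proposition~\ref{prop-steps}, for bounded continuous $F$ supported in $\{Y>-N\}$,
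\[
\E\Big[\delta_k\sum_nF(\phi^k_{t_n})\,\Xi(\theta_{t_n}f^k)\Big]=\int F(\phi)\,\mathsf Q^{\delta_k}(\phi,\Xi)\,\wt\Gamma(d\phi).
\]
The expression in brackets is bounded by a multiple of $\tau_N(\phi^k)+1$. On the right, the outer marginal of $F\wt\Gamma$ has an integrable density with respect to that of $P'$. Letting $k\to\infty$ gives
\[
\E\int_0^\infty F(\phi_t)\,\Xi(\theta_tf)\,dt=\int F(\phi)\,\mathsf Q(\phi,\Xi)\,\wt\Gamma(d\phi).
\]
In other words, quantum natural time QLE seen from a capacity-typical time is capacity time QLE in a field with law $\wt\Gamma$.

By Theorems~\ref{thm-phase} and~\ref{thm-cont}, a.s.\ every pair $(\phi_t,\theta_tf)$ has the area behavior asserted in Theorem~\ref{thm-MS}. For $\kappa\le4$ we need only $\cA_\phi(K_\cS)=0$. Up to time $t_0$, this behavior depends only on the chain and the outer field. It therefore holds $\wt\Gamma\otimes\mathsf Q$-a.e., and hence $P'\otimes\mathsf Q$-a.s. Since $t_0$ was arbitrary, the theorem follows.
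\end{proof}

\section{Open problems}\label{sec-open}

Uniqueness of the subsequential limit \cite[Question 7.3]{AM} remains open. Our construction suggests a stronger form of it.

\begin{question}
Do all admissible clocks, and the scheme of \cite{AM}, lead to the same limit?
\end{question}

\begin{question}
For $3-2\sqrt2<\kappa\le1$, what is the driving measure, and does the limit branch? Can the tip be resampled at $\kappa=3-2\sqrt2$?
\end{question}

Our proof of Lemma~\ref{lem-mink} breaks down at $\gamma=2$, where $\mathsf z'(\frac12)=0$.

\begin{question}
Does Theorem~\ref{thm-cont} hold for $\kappa=4$? Does Theorem~\ref{thm-MS} hold with Lebesgue measure in place of quantum area?
\end{question}

\end{document}
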